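# Constant Regret in General Convex Games via Integral Adaptive Gains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give uncoupled learning dynamics under which every player's regret is bounded independently of the horizon in every smooth convex game. The best previous bounds for this class grow like $\log T$. Our learner solves one regularized-leader problem per round, with any strongly convex regularizer. It moves toward the solution at a speed set by an integral adaptive gain, a device from distributed equilibrium seeking. Its squared path length is bounded on every gradient sequence, so the players need not coordinate their parameters. For normalized $n$-player Euclidean games the regret is at most $57\sqrt n$ in every dimension, and we prove a matching lower bound. We also show that the recent $O(\sqrt n\log d)$ bounds for finite games are nearly optimal among deterministic dynamics.

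## 1. Introduction

### 1.1 Setting

Player $i\in[n]$ chooses $x_i$ from a compact convex subset $X_i$ of a finite-dimensional normed space. Its utility $u_i(x)$ is concave in $x_i$, with gradient $v_i(x)=\nabla_{x_i}u_i(x)$. We call the game a *smooth convex game* if

$$\|v_i(x)\|_*\le G_i,\qquad \|v_i(x)-v_i(y)\|_*^2\le\sum_{j}L_{ij}^2\|x_j-y_j\|^2 .\tag{1}$$

No monotonicity or multilinearity is assumed. A *unit game* is one in which all norms are Euclidean, each $X_i$ lies in a unit ball, and $G_i=L_{ij}=1$.

In round $t$ the players choose a profile $x^t$, and player $i$ observes only $v_i(x^t)$. Its regret is

$$\mathrm{Reg}_i(T)=\max_{b\in X_i}\sum_{t=1}^T\big(u_i(b,x^t_{-i})-u_i(x^t)\big).$$

The uniform distribution on $x^1,\dots,x^T$ is a coarse correlated equilibrium (CCE) up to error $\max_i\mathrm{Reg}_i(T)/T$. We ask whether uncoupled dynamics can keep every regret bounded in all smooth convex games.

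### 1.2 Best previous results

**Convex games.** Syrgkanis et al. [1] obtained regret $O(T^{1/4})$ by optimistic learning. Farina et al. [2] obtained $O(\log T)$ for general convex games, with a bound proportional to $nd\log T$ in dimension $d$. Soleymani, Piliouras and Farina [3] obtained $O(\log T)$ for a broad family of regularizers. To my knowledge, $\log T$ is the best known dependence for this class. Constant regret was known under extra structure such as variational stability [4].

**Finite games with $d$ actions.** Following the polylogarithmic bound of [5], constant regret was achieved in 2026:

| Authors | Regret |
|---|---|
| Liu, Farina and Ozdaglar [6] | $O(n^{21}\log^4 d)$ |
| Abbadi, Laraki and Mertikopoulos [7] | $O(n^3\log^2d)$ |
| Soleymani and Piliouras [8] | $O(\sqrt n\log d)$ |
| Ha and Luo [9], also for 0/1-polyhedral games | $O(\sqrt n\log d)$ |

These theorems concern multilinear utilities and finitely many pure actions. Discretizing a convex set to accuracy $1/T$ brings back both $\log T$ and the dimension.

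**Lower bounds.** Lower bounds are known for two-player matrix games [10] and for fixed-step Optimistic Hedge [11]. Ha and Luo leave the optimality of their algorithm open.

### 1.3 The learner and the new results

Let $X$ be compact and convex, and let $H>0$. Let $h:X\to[0,H]$ be continuous and 1-strongly convex with respect to the norm. Strong convexity at a midpoint shows that the diameter $D$ of $X$ satisfies $D^2\le 8H$.

**Algorithm $\mathsf A(\lambda)$, for $\lambda>0$.** Start from any $x_1\in X$, with gain $m_1=1$. After playing $x_t$ and observing $g_t$, set

$$
\begin{aligned}
z_t&=\arg\max_{z\in X}\Big\{\Big\langle \sum_{s\le t}g_s+2m_tg_t,\;z\Big\rangle-\lambda m_t^3\,h(z)\Big\},\\
x_{t+1}&=x_t+\frac{z_t-x_t}{m_t},\\
m_{t+1}&=m_t+\frac{\|z_t-x_t\|^2}{48H}.
\end{aligned}
$$

Since $m_t\ge1$, every iterate lies in $X$. Write

$$\hat G_T=\max_{t\le T}\|g_t\|_*,\qquad V_T=\sum_{t=2}^T\|g_t-g_{t-1}\|_*^2 .$$

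**Theorem 1.** For every sequence $(g_t)$ and every $T$, algorithm $\mathsf A(\lambda)$ satisfies

$$\sum_{t=1}^{\infty}\|x_{t+1}-x_t\|^2\le56H,\tag{2}$$

$$\max_{b\in X}\sum_{t=1}^T\langle g_t,b-x_t\rangle\le3\lambda H+\frac{88\hat G_T^2+16V_T}{\lambda}.\tag{3}$$

In a game, let player $i$ use a regularizer with values in $[0,H_i]$, and put $\Lambda_i^2=\sum_jL_{ij}^2H_j$.

**Theorem 2 (constant regret).** In a smooth convex game, let each player $i$ run $\mathsf A(\lambda_i)$ with an arbitrary $\lambda_i>0$. Then, for all $i$ and $T$,

$$\mathrm{Reg}_i(T)\le3\lambda_iH_i+\frac{88G_i^2+896\Lambda_i^2}{\lambda_i}.$$

In particular, the empirical distribution of play is an $O(1/T)$-approximate CCE. The best choice of $\lambda_i$ gives $\mathrm{Reg}_i(T)\le\sqrt{H_i}\,(33G_i+104\Lambda_i)$.

Three special cases illustrate the bound.

- **Unit games.** Taking $h=\frac12\|\cdot\|_2^2$ and $\lambda_i=19\sqrt n$ gives regret at most $57\sqrt n$, with one projection per player per round.
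- **The $\ell_1$ setting of [2].** Suppose each $X_i$ lies in the unit $\ell_1$-ball of $\mathbb R^d$, with $d\ge3$, $G_i=1$ and $\|v_i(x)-v_i(y)\|_\infty\le\sum_j\|x_j-y_j\|_1$. Take $L_{ij}^2=n$, and let $h$ be a multiple of $\|\cdot\|_p^2$ with $p=1+1/\ln d$. Then $H_i=O(\log d)$, and the regret is $O(n\log d)$ instead of $O(nd\log T)$.
- **Quantum games.** For $d\times d$ density matrices and payoff observables of norm at most 1, the trace norm and von Neumann entropy give $O(n\log d)$.

The next result adds protection against adversaries and removes the need to tune $\lambda$.

**Theorem 3 (self-tuning).** For every $\sigma>0$ there is a restarted version $\mathsf A^+(\sigma)$ whose regret on every sequence is at most

$$70\sqrt H\,\max\Big\{\sigma,\;2\sqrt{\hat G_T^2+V_T}\Big\}.$$

This is $O(\sqrt T)$ for bounded gradients. Suppose each player runs $\mathsf A^+(\sigma_i)$, and put $A_i^2=G_i^2+56\Lambda_i^2$ and $r=\max\{1,\max_jA_j/\sigma_j\}$. Then, for all $i$ and $T$,

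$$\mathrm{Reg}_i(T)\le70\sqrt{H_i}\,\max\Big\{\sigma_i,\;2A_i\sqrt{4+2\log_2r}\Big\}.$$

For the lower bounds, a *dynamics* is any rule that chooses the whole profile $x^t$ from the past feedback of all players. It knows the action sets but not the utilities, and it may be centralized.

**Theorem 4 (optimality).** Let $n\ge32$ and $M=\lfloor n/32\rfloor$. For every possibly randomized dynamics there is a unit game, in dimension $O(n^5)$, in which $\max_i\mathrm{Reg}_i(M)\ge\sqrt M/4$ with probability at least $1/2$.

Thus the best regret bound for unit games that is uniform in horizon and dimension is $\Theta(\sqrt n)$.

**Theorem 5 (finite games).** There are absolute constants $c,C>0$ with the following property. Let $d\ge2$, $\ell=\lfloor\log_2d\rfloor$ and $\kappa=\ln(2n\ell)$, and suppose $n\ge C\kappa$. For every deterministic dynamics that observes exact expected-utility vectors, there is an $n$-player, $d$-action game with payoffs in $[0,1]$ such that

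$$\sup_T\max_i\mathrm{Reg}_i(T)\ge c\,\ell\sqrt{n/\kappa}.$$

In this range, the bounds of [8, 9] are therefore optimal among deterministic dynamics up to a factor $O(\sqrt\kappa)$.

### 1.4 The idea

Bianchi and Grammatico [12] study equilibrium seeking in strongly monotone games over networks. Extending De Persis and Grammatico [13], they replace a globally tuned gain by local gains obeying $\dot k=\gamma\|\rho\|^2$, where $\rho$ is a disagreement signal. In their Lyapunov analysis, the growth of the gain is paid for by the dissipation that the disagreement produces. Following Romano and Pavel [14], they also steer agents with inertia through a look-ahead coordinate of the form $\zeta=x+c\dot x$.

We apply their integral law to the look-ahead time itself:

$$z=x+m\dot x,\qquad \dot m=\gamma\|z-x\|^2 .$$

Without monotonicity, $m$ may diverge. This is harmless, because

$$\int\|\dot x\|^2=\frac1\gamma\int\frac{\dot m}{m^2}\le\frac1{\gamma\, m(0)}$$

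in any case. The remaining task is to choose $z$ so that the dissipation pays for the growth of $m$. The weights $2m$ and $m^3$ in the algorithm do this.

The step defining $z_t$ is optimistic follow-the-regularized-leader [15] with an enlarged prediction weight, and enlarged optimism also appears in [8]. Averaging leader iterates appears in [16]. Spending negative regret to slow a learner down is the principle of cautious optimism [3, 9]. The new feature here is that (2) holds unconditionally, so no stability condition couples the players' step sizes.

## 2. Proofs of Theorems 1 and 2

Put $\rho_t=z_t-x_t$ and $\Delta_t=m_{t+1}-m_t=\|\rho_t\|^2/(48H)$. Since $D^2\le8H$, we have $0\le\Delta_t\le1/6$, and hence $m_{t+1}\le\frac76m_t$.

**Step 1: movement.** We have

$$\sum_t\|x_{t+1}-x_t\|^2=48H\sum_t\frac{\Delta_t}{m_t^2}\le56H\sum_t\Big(\frac1{m_t}-\frac1{m_{t+1}}\Big)\le56H .$$

This proves (2).

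**Step 2: a Lyapunov function.** Fix $T$ and write $G=\hat G_T$. For $t\ge1$ define

$$p_t=2m_tg_t,\qquad K_t=\lambda m_t^3,\qquad \phi_t(z)=\Big\langle\sum_{s\le t}g_s+p_t,z\Big\rangle-K_th(z).$$

Set $p_0=0$, $K_0=0$ and $\phi_0=0$. For $t\ge1$, the point $z_t$ maximizes $\phi_t$ on $X$. Define

$$E_t=2\max_X\phi_t-\phi_t(x_{t+1})-\langle p_t,x_{t+1}\rangle-\sum_{s\le t}\langle g_s,x_s\rangle ,$$

so that $E_0=0$. For every $b\in X$ we have $2\max_X\phi_T-\phi_T(x_{T+1})\ge\phi_T(b)$. Therefore

$$
\begin{aligned}
\sum_{t\le T}\langle g_t,b-x_t\rangle&\le E_T+K_Th(b)+\langle p_T,x_{T+1}-b\rangle\\
&\le E_T+\lambda Hm_T^3+2GDm_T.
\end{aligned}\tag{4}
$$

**Step 3: dissipation.** The function $\phi_t$ is $K_t$-strongly concave and is maximized at $z_t$. Also, $x_{t+1}$ is the convex combination of $x_t$ and $z_t$ with weight $1/m_t$ on $z_t$. Hence

$$\phi_t(x_{t+1})-\phi_t(x_t)\ge\frac{\phi_t(z_t)-\phi_t(x_t)}{m_t}\ge\frac\lambda2m_t^2\|\rho_t\|^2 .$$

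Let

$$\psi_t=\phi_t-\phi_{t-1}=\langle g_t+p_t-p_{t-1},\cdot\rangle-(K_t-K_{t-1})h.$$

The terms of $E_t-E_{t-1}$ satisfy

$$
\begin{aligned}
2\max_X\phi_t-2\max_X\phi_{t-1}&\le2\psi_t(z_t),\\
-\phi_t(x_{t+1})+\phi_{t-1}(x_t)&\le-\psi_t(x_t)-\tfrac\lambda2m_t^2\|\rho_t\|^2,\\
-\langle p_t,x_{t+1}\rangle+\langle p_{t-1},x_t\rangle&=-2\langle g_t,\rho_t\rangle-\langle p_t-p_{t-1},x_t\rangle .
\end{aligned}
$$

Since $K_t\ge K_{t-1}$ and $h(x_t)-2h(z_t)\le H$,

$$2\psi_t(z_t)-\psi_t(x_t)\le\langle g_t+p_t-p_{t-1},\,x_t+2\rho_t\rangle+(K_t-K_{t-1})H .$$

Add these relations and the remaining term $-\langle g_t,x_t\rangle$. The terms $\langle g_t,x_t\rangle$, $\langle g_t,\rho_t\rangle$ and $\langle p_t-p_{t-1},x_t\rangle$ cancel, leaving

$$E_t-E_{t-1}\le2\langle p_t-p_{t-1},\rho_t\rangle+(K_t-K_{t-1})H-\frac\lambda2m_t^2\|\rho_t\|^2.\tag{5}$$

**Step 4: the dissipation pays for the gain.** With $g_0=0$ and $m_0=1$,

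$$p_t-p_{t-1}=2m_t(g_t-g_{t-1})+2(m_t-m_{t-1})g_{t-1}.$$

Young's inequality gives

$$2\langle p_t-p_{t-1},\rho_t\rangle\le\frac{16}\lambda\|g_t-g_{t-1}\|_*^2+\frac\lambda4m_t^2\|\rho_t\|^2+4GD(m_t-m_{t-1}).$$

From $m_{t+1}\le\frac76m_t$ we get $m_{t+1}^3-m_t^3\le4m_t^2\Delta_t$. The integral law therefore yields

$$\frac\lambda4m_t^2\|\rho_t\|^2=12\lambda Hm_t^2\Delta_t\ge3\lambda H\,(m_{t+1}^3-m_t^3).$$

Summing (5) and using $m_{T+1}\ge m_T$ gives

$$E_T\le\frac{16}\lambda(G^2+V_T)+4GDm_T+\lambda Hm_T^3-3\lambda H(m_T^3-1).$$

By (4), the left side of (3) is at most

$$3\lambda H+\frac{16}\lambda(G^2+V_T)+6GDm_T-\lambda Hm_T^3 .$$

Finally,

$$6GDm_T\le\frac{72G^2}\lambda+\frac{\lambda D^2m_T^2}8\le\frac{72G^2}\lambda+\lambda Hm_T^3 .$$

This proves (3) and Theorem 1. ∎

**Proof of Theorem 2.** By (1) and (2),

$$\sum_{t\ge2}\|v_i(x^t)-v_i(x^{t-1})\|_*^2\le\sum_jL_{ij}^2\cdot56H_j=56\Lambda_i^2 .$$

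By concavity, $\mathrm{Reg}_i(T)\le\max_b\sum_t\langle v_i(x^t),b-x_i^t\rangle$. Now apply (3). The last assertion follows by minimizing over $\lambda_i$. ∎

The proof uses only property (2) of the other players. Player $i$'s bound therefore holds even if the feedback of every other player is arbitrarily corrupted.

## 3. Proof of Theorem 3

Let $W_t=\hat G_t^2+V_t$, computed from the entire history. Algorithm $\mathsf A^+(\sigma)$ keeps a budget $B$, initially $\sigma$, and runs $\mathsf A(5B/\sqrt H)$. If $W_t>B^2$ after round $t$, call that round *terminal*. The algorithm then replaces $B$ by $2\sqrt{W_t}$ and starts a fresh copy of $\mathsf A$ from $x_{t+1}$, the point computed by the old copy.

Let $B_1,\dots,B_k$ be the budgets set up to the end of round $T$, and put $\bar B=\max\{\sigma,2\sqrt{W_T}\}$. Each new budget is more than twice the preceding one, and $B_k\le\bar B$. Thus

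$$\sum_jB_j\le2\bar B,\qquad k\le1+\log_2(\bar B/\sigma).\tag{6}$$

On the nonterminal rounds of a copy with budget $B$, we have $W_t\le B^2$. By (3), the regret over these rounds is at most $(15+88/5)B\sqrt H\le33B\sqrt H$. A terminal round costs at most $\sqrt{W_t}\,D\le2B'\sqrt H$, where $B'$ is the new budget. The total regret is therefore at most $35\sqrt H\sum_jB_j\le70\sqrt H\,\bar B$. This is the first claim.

In self-play, fix $T$ and let $k$ be the largest number of budgets set by any player. Applying (2) to each copy bounds player $j$'s squared movement by $56H_jk$. By (1), player $i$ then has $W_T\le A_i^2k$. Applying (6) to a player attaining $k$ gives

$$k\le1+\log_2(2r\sqrt k)\le2+\log_2r+k/2 .$$

Hence $k\le4+2\log_2r$. Substituting $W_T\le A_i^2k$ into the first claim finishes the proof. ∎

## 4. Proof of Theorem 4

We use a chain of hidden directions, following Nemirovski and Yudin [17], with random rotations and thresholding as in [18].

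**The chain.** Let $\varepsilon=M^{-1/2}$ and $\beta=1/(8M)$. For $y\in\mathbb R^M$ define

$$\tilde y_j=\operatorname{sign}(y_j)(|y_j|-\beta)_+\quad(j\in[M]),\qquad \tilde y_0=\varepsilon,$$

$$w_j=\frac{\tilde y_{j-1}-\tilde y_j}{\varepsilon},\qquad F(y)=\frac{w}{\max\{1,\|w\|\}}.$$

Soft thresholding and projection are nonexpansive. So $F$ is $(2/\varepsilon)$-Lipschitz, and $\|F\|\le1$. It has two further properties.

**(a)** If $|y_j|\le\beta$ for all $j\ge t$, then $F(y)$ is supported on the first $t$ coordinates. It is also unchanged when $y_t,\dots,y_M$ are set to zero. Both facts are immediate from the definition.

**(b)** If $|y_M|\le\beta$, then $\langle F(y),\varepsilon\mathbf 1-y\rangle\ge3\varepsilon/8$.

To prove (b), put $e_j=\varepsilon-\tilde y_j$, so that $e_0=0$ and $e_M=\varepsilon$. Then

$$\sum_{j=1}^M w_je_j=\frac1\varepsilon\sum_{j=1}^M(e_j-e_{j-1})e_j=\frac\varepsilon2\,(1+\|w\|^2).$$

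Hence $\langle F(y),\varepsilon\mathbf 1-\tilde y\rangle\ge\varepsilon/2$. Since $\|y-\tilde y\|\le\beta\sqrt M=\varepsilon/8$, property (b) follows.

**The game.** Let every $X_i$ be the unit ball of $\mathbb R^N$, where $N=M+128nM^4$. Let $Q$ be an $N\times M$ matrix with orthonormal columns $q_1,\dots,q_M$. Define

$$s_{-i}=\frac1n\sum_{j\ne i}x_j,\qquad v_i(x)=QF(Q^\top s_{-i}),\qquad u_i(x)=\langle v_i(x),x_i\rangle .$$

Each $u_i$ is linear in $x_i$, and $\|v_i\|\le1$. In the joint Euclidean norm, $v_i$ is Lipschitz with constant $2\sqrt{M/n}\le1$. So this is a unit game.

Let $b=\varepsilon Q\mathbf 1$, a unit vector, and let $s=\frac1n\sum_jx_j$. We have $\|v_i(x)-QF(Q^\top s)\|\le2/(\varepsilon n)$. If $|\langle q_M,x_i\rangle|\le\beta$ for every $i$, then (b) gives

$$\frac1n\sum_i\langle v_i(x),b-x_i\rangle\ge\frac{3\varepsilon}8-\frac4{\varepsilon n}\ge\frac\varepsilon4 .\tag{7}$$

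**The directions stay hidden.** Draw $Q$ uniformly at random. Consider an auxiliary run in which the round-$t$ feedback is computed after setting coordinates $t,\dots,M$ of each $Q^\top s_{-i}$ to zero. By (a) and induction, $x^t$ in this run depends only on the random seed and $q_1,\dots,q_{t-1}$.

Conditionally on these, each $q_j$ with $j\ge t$ is uniform on the unit sphere of a subspace of dimension at least $N-M$. Hence $\mathbb E\langle q_j,x_i^t\rangle^2\le1/(N-M)$. By Markov's inequality and a union bound, the event

$$|\langle q_j,x_i^t\rangle|\le\beta\quad\text{for all }i\text{ and all }t\le j\le M$$

fails with probability at most $nM^2/(\beta^2(N-M))=1/2$.

On this event, (a) shows that the auxiliary and true runs coincide, and (7) holds in all $M$ rounds. The players' average regret is then at least $M\varepsilon/4=\sqrt M/4$. By averaging, some fixed $Q$ achieves this with probability at least $1/2$ over the seed. ∎

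## 5. Proof of Theorem 5

We again hide a chain, now selecting its active link by a softmax as in the exponential mechanism [19]. Exact expected utilities could reveal later links through events of tiny probability. We remove this leak by corrections that preserve earlier answers, an idea used for matrix games in [20, 10].

**Parameters.** Put

$$\varepsilon=\sqrt{8\kappa/n},\qquad \delta=e^{-\varepsilon^2n/2}=(2n\ell)^{-4},\qquad R=\Big\lfloor\frac1{3(21\varepsilon)^2}\Big\rfloor,\qquad M=\ell R .$$

Choose $C$ large enough that $R\ge1$. Then $n^{-1/2}\le\varepsilon\le1/21$ and $M\le n\ell$. We construct payoffs in $[-2,2]$. Rescaling to $[0,1]$ costs a factor of 4.

Label the actions by vectors in $\{\pm1\}^\ell$, using every vector at least once. Split $[M]$ into $\ell$ blocks of size $R$, and let $k(j)$ be the block containing $j$. Draw independent uniform vectors $\xi_1,\dots,\xi_M\in\{\pm1\}^n$. For a pure profile $a$, write $a_{i,k}$ for coordinate $k$ of the label of $a_i$, and define

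$$q_{j,i}(a_i)=\xi_{j,i}\,a_{i,k(j)},\qquad y_j(a)=\sum_iq_{j,i}(a_i),$$

$$w_j(a)=\exp\Big(\varepsilon\min\big\{0,\ \varepsilon n-y_j(a),\ y_1(a)-\varepsilon n,\dots,y_{j-1}(a)-\varepsilon n\big\}\Big),$$

$$U_i^t(a)=\frac{\sum_{j\le t}w_j(a)\,q_{j,i}(a_i)}{1+\sum_{j\le t}w_j(a)}\in[-1,1].$$

The game $U^t$ depends only on $\xi_1,\dots,\xi_t$. For $1\le t<M$,

$$|U_i^{t+1}(a)-U_i^t(a)|\le2w_{t+1}(a)\le2e^{\varepsilon y_t(a)-\varepsilon^2n}.$$

Changing $a_i$ changes $y_t$ by at most 2, and $e^{2\varepsilon}\le2$. Also, $\mathbb E e^{\varepsilon y_t(a)}\le e^{\varepsilon^2n/2}$ for fixed $a$. Thus, for every $a_{-i}$,

$$\mathbb E\Big[\max_{a_i}|U_i^{t+1}(a)-U_i^t(a)|\ \Big|\ \xi_1,\dots,\xi_{t-1}\Big]\le4\delta.\tag{8}$$

**Preserving earlier answers.** Set $\tilde U^1=U^1$, and answer round $t$ using the game $\tilde U^t$. We define $\tilde U^{t+1}$ as follows.

For each $i$, consider the span of the product distributions $x^1_{-i},\dots,x^t_{-i}$, viewed as vectors indexed by $a_{-i}$. By Auerbach's lemma and the Hahn–Banach theorem, this span has a basis $(\mu_\alpha)$, and there are functions $(\chi_\alpha)$ of $a_{-i}$, such that

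$$\|\mu_\alpha\|_1=\|\chi_\alpha\|_\infty=1,\qquad \langle\mu_\alpha,\chi_{\alpha'}\rangle=\mathbf 1[\alpha=\alpha'].$$

Choose them as a function of the span. For each action $a_i$, put $f=(U_i^{t+1}-U_i^t)(a_i,\cdot)$ and set

$$\tilde U_i^{t+1}(a_i,\cdot)=\tilde U_i^t(a_i,\cdot)+f-\sum_\alpha\langle\mu_\alpha,f\rangle\chi_\alpha .$$

The increment is orthogonal to the span, so the answers in rounds $1,\dots,t$ are unchanged. Consequently $x^1,\dots,x^M$ is the true run of the dynamics on the single game $\tilde U^M$.

By induction, $\tilde U^t$ depends only on $\xi_1,\dots,\xi_t$, and $x^t$ depends only on $\xi_1,\dots,\xi_{t-1}$. So the bases used at step $t$ are fixed under the conditioning in (8). Each has at most $M$ elements. Summing over players and steps, the quantity $Z=\max_i\|\tilde U_i^M-U_i^M\|_\infty$ satisfies

$$\mathbb EZ\le4nM^2\delta\le\frac1{4n}.$$

**A good outcome.** Let $b_i$ be an action whose $k$th label is the sign of $\sum_{j:k(j)=k}\xi_{j,i}$, with $\operatorname{sign}0=1$. If $S_R$ is a sum of $R$ independent signs, symmetry and Khintchine's inequality give

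$$\mathbb E\,q_{j,i}(b_i)=\mathbb E|S_R|/R\ge(3R)^{-1/2}\ge21\varepsilon .$$

Consider three events.

1. $Z\le\varepsilon/2$. By Markov's inequality, this fails with probability at most $1/(2\sqrt n)$.
2. $y_j(b)\ge20\varepsilon n$ for all $j$. The summands of $y_j(b)$ are independent across players. By Hoeffding's inequality, this fails with probability at most $M\delta$.
3. $\Pr_{a\sim x^t}[y_M(a)>\varepsilon n]\le1/10$ for all $t\le M$. Each $x^t$ is independent of $\xi_M$. By Hoeffding's and Markov's inequalities, this fails with probability at most $10M\delta$.

The failure probabilities sum to less than 1. Fix an outcome in which all three events hold.

**The regret.** Put $\pi_j=w_j/(1+\sum_{s\le M}w_s)$. A unilateral deviation changes each $\ln w_j$ by at most $2\varepsilon$. Softmax is 2-Lipschitz from $\ell_\infty$ to $\ell_1$, so the deviation changes $\pi$ by at most $4\varepsilon$ in $\ell_1$. Therefore

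$$\frac1n\sum_i\big(U_i^M(b_i,a_{-i})-U_i^M(a)\big)\ge\frac1n\sum_j\pi_j(a)\big(y_j(b)-y_j(a)\big)-4\varepsilon.\tag{9}$$

If $y_j(a)>2\varepsilon n$, then $\pi_j(a)\le\delta^2$. Hence

$$\frac1n\sum_j\pi_j(a)y_j(a)\le2\varepsilon+M\delta^2\le3\varepsilon .$$

If $y_M(a)\le\varepsilon n$, then the first $j$ with $y_j(a)\le\varepsilon n$ has $w_j(a)=1$, so $\sum_j\pi_j(a)\ge1/2$. By events 2 and 3, the expectation of (9) under each $x^t$ is at least

$$\tfrac9{10}\cdot\tfrac12\cdot20\varepsilon-3\varepsilon-4\varepsilon=2\varepsilon .$$

Passing from $U^M$ to $\tilde U^M$ loses at most $2Z\le\varepsilon$ per round. The players' average regret at time $M$ is therefore at least $M\varepsilon$. Since $R\ge1/(6(21\varepsilon)^2)$, this is at least an absolute constant times $\ell\sqrt{n/\kappa}$. ∎

## 6. Scope

All results concern external regret, and a player's guarantee assumes that its own gradient feedback is exact. On finite games, Theorem 2 gives $O(n\log d)$, which does not improve the specialized upper bounds of [8, 9]. The contribution there is Theorem 5. Removing its factor $\sqrt\kappa$ and extending it to randomized dynamics are left open.
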